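\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\diampar}[1]{\vspace{.5em}\noindent $\diamond$ {\itshape #1.}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\er}{\mathfrak{e}}
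\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pin}{\partial^{-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bU}{\bar U}
\newcommand{\hU}{\hat U}
\newcommand{\hu}{\hat u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Burgers Turbulence in the Vanishing Mach Number Limit]
{Burgers Turbulence as the Vanishing Mach Number Limit\\ of Stochastic Compressible Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R60, 76N06, 37L40, 35B25, 35D40}
\keywords{Stochastic compressible Navier-Stokes equations, zero-Mach limit, inviscid limit,
stochastic Burgers equation, invariant measures}

\begin{abstract}
We identify the vanishing Mach number limit of the long-time statistics of the one-dimensional
stochastic Navier-Stokes equations, for every pressure exponent $\gamma>1$ and with no restriction
on the Reynolds number. After normalization, all invariant measures, and the long-time averages of
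all solutions, converge to the invariant measure of a stochastic Burgers equation. For noise of size
$\eps^\beta$, where $\eps$ is the Mach parameter, the limit is Gaussian if $\beta>0$, the viscous
Burgers measure if $\beta=0$, and the inviscid measure of E, Khanin, Mazel, and Sinai if
$-\frac32<\beta<0$. The proof needs neither $BV$ nor $L^\infty$ bounds. The entropy condition in
the limit comes from a minimum principle for the primitive of a specially constructed entropy.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper describes the statistically steady states of a randomly stirred, slightly compressible
gas between two walls. The density $\rho$ and the velocity $u$ solve
\begin{equation}\tag{NS}\label{NS}
\begin{cases}
\d\rho+(\rho u)_x\d t=0,\\
\d(\rho u)+(\rho u^2+\eps^{-2}\rho^\gamma)_x\d t=u_{xx}\d t+\eps^\beta\rho\sigma\d W_t
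\end{cases}
\end{equation}
for $x\in(0,1)$, with $\gamma>1$ and
\begin{equation}\label{BC}
u(t,0)=u(t,1)=0,\qquad \int_0^1\rho(t,x)\d x=1 .
\end{equation}
Chen, Coti Zelati, and Yeung \cite{CCY} showed that linear acoustics governs the limit $\eps\to0$
when $\beta>\frac12$. Under stronger forcing the sound waves should steepen into shocks, and the
classical picture of acoustic turbulence \cite{KP} is a random ensemble of such weak shocks.
Our goal is to prove this picture for \eqref{NS}.

Multiply time by the sound speed $\sqrt\gamma/\eps$ and divide the velocity by it. This gives the
\emph{rescaled system}
\begin{equation}\tag{RS}\label{RS}
\begin{cases}
\d\rho+(\rho u)_x\d t=0,\\
\d(\rho u)+(\rho u^2+p(\rho))_x\d t=\kappa u_{xx}\d t+\sqrt I\,\rho\sigma\d W_t,
\end{cases}
\qquad p(\rho)=\frac{\rho^\gamma}{\gamma},
\end{equation}
with $\kappa=\eps/\sqrt\gamma$ and $I=\kappa^3\eps^{2\beta}$. We treat $\kappa>0$ and $I>0$ as
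independent parameters. A wave of amplitude $\delta$ is expected to lose energy at rate
$\kappa\delta^2$ by friction and at rate $\delta^3$ in shocks. We therefore define
$\delta,h,a,\nu$ by
\begin{equation}\label{param}
I=\delta^2h,\qquad h=\max\{\delta,\kappa\},\qquad a=\frac\delta h,\qquad \nu=\frac\kappa h .
\end{equation}
Thus $\delta$ is the predicted Mach number of the flow, $a/\nu$ is its Reynolds number, and
$\max\{a,\nu\}=1$.

Extend $\rho$ evenly, and $u$ and $\sigma$ oddly, to $\T=\R/2\mathbb Z$. The state $U=(\rho,u)$ is
then determined by the even and odd parts of its \emph{acoustic profile}
\[
\cA(U)=\delta^{-1}\big(\rho-1+\sqrt\rho\,u\big)\in L^2(\T).
\]
In the variables $\tau=ht$ and $y=x-t$, the profile formally solves the Burgers equation
\begin{equation}\tag{B}\label{B}
\d V+\frac{\gamma+1}{4}\,a\,VV_y\d\tau=\frac\nu2V_{yy}\d\tau+\d\xi,\qquad y\in\T,
\end{equation}
where $\xi$ is a spatially homogeneous Wiener process. We justify \eqref{B} as $h\to0$, on finite
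time intervals and for the long-time statistics, whatever the ratio of $\delta$ to $\kappa$.

\subsection{Stochastic Navier-Stokes and Burgers equations}
Invariant measures for \eqref{NS} with $\gamma=1$ were constructed in \cite{CGT}, and for
one-dimensional capillary fluids in \cite{DPS}. Stationary weak solutions in three dimensions were
obtained in \cite{BFHM}. These works keep the viscosity fixed.

Much more is known for \eqref{B}. Sinai \cite{Sin} constructed its invariant measure in the viscous
case. E, Khanin, Mazel, and Sinai \cite{EKMS} treated the inviscid case and described the shocks.
Sharp bounds on the structure functions and the energy spectrum are proved in \cite{BK}. We know of
no earlier derivation of these measures from the equations of a compressible fluid.

\subsection{Vanishing Mach number limit}
For stochastic flows at fixed viscosity, the incompressible limit on finite time intervals is due
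to Breit, Feireisl, and Hofmanov\'a \cite{BFH}. The acoustic approximation of \cite{CCY} holds for
$\beta>\frac12$, on finite time intervals if $\gamma\ge1$ and for invariant measures if $\gamma=1$.

Without noise, the resonant interaction of periodic sound waves was studied by Masmoudi \cite{Mas}
and Danchin \cite{Dan}. For hyperbolic systems, weakly nonlinear geometric optics was justified past
the formation of shocks by DiPerna and Majda \cite{DM}, Schochet \cite{Sch}, and Chen, Xiang, and
Zhang \cite{CXZ}, in the class of small $BV$ solutions. Small $BV$ solutions are also known to be
inviscid limits for a class of density-dependent viscosities \cite{CKV}. For constant viscosity and
finite-energy data, Chen and Perepelitsa \cite{CP} obtained subsequential limits that solve the
Euler equations and satisfy the energy inequality. They point out that other convex entropies need
not have signed dissipation. We work in this finite-energy setting.

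\subsection{Main results}
Let $W=(W^k)_{k\ge1}$ be independent Wiener processes on a filtered probability space, and write
$\sigma\d W=\sum_k\sigma_k\d W^k$. As in \cite{CCY}, we assume only that
\[
\sigma_k\in H^2(0,1)\cap H^1_0(0,1),\qquad \sum_k\|\sigma_k\|_{H^2}^2<\infty .
\]
Write $\sigma_k=\sum_j\sigma_{kj}\sin(j\pi x)$. With independent Wiener processes $B_j,B_j'$, the
noise in \eqref{B} is
\[
\xi(\tau,y)=\sum_{j\ge1}\bar\sigma_j\big(B_j(\tau)\cos(j\pi y)+B_j'(\tau)\sin(j\pi y)\big),
\qquad \bar\sigma_j^2=\frac12\sum_k\sigma_{kj}^2 .
\]
When $\nu=0$, solutions of \eqref{B} are entropy solutions; see Section \ref{sec:B}.

We write $\av f$ for the mean of $f$ over $\T$, $\|f\|=\av{f^2}^{1/2}$, and $\pin f$ for the
mean-zero primitive of $f-\av f$. Initial data are $\mathcal F_0$-measurable and lie in
$H^1\times H^1_0$, with $\rho>0$ and $\av\rho=1$. The energy and the modified energy are
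\begin{gather*}
E=\av e,\qquad e=\frac12\rho u^2+H(\rho),\qquad
H(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)},\\
\cE=E+\big\langle\tfrac12\rho\tilde u^2+H(\rho)\big\rangle,\qquad
\tilde u=u+\kappa\rho^{-2}\rho_x .
\end{gather*}
Both theorems concern an arbitrary sequence of parameters \eqref{param} such that
\begin{equation}\label{seq}
h_n\to0,\qquad (a_n,\nu_n)\to(a,\nu).
\end{equation}
The second condition always holds along a subsequence. The first result is the finite-time limit.

\begin{theorem}\label{thm1}
Let $\gamma>1$ and assume \eqref{seq}. Let $U_n$ solve \eqref{RS} with
$\ex\,\cE(U_n(0))\lesssim\delta_n^2$, and suppose that $\pin\cA(U_n(0))\to\pin V_0$ in law in
$C(\T)$. Then, for every $T>0$,
\[
\cA\big(U_n(\tau/h_n)\big)(y+\tau/h_n)\longrightarrow V(\tau,y)
\qquad\text{in law in }L^2((0,T)\times\T),
\]
where $V$ solves \eqref{B} with initial datum $V_0$ independent of $\xi$.
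\end{theorem}

We call a probability measure $\mu$ a \emph{statistical equilibrium} of \eqref{RS} if it is either
an invariant measure or a long-time average of a solution,
\begin{equation}\label{avg}
\mu=\frac1S\int_0^S\operatorname{Law}U(t)\d t\qquad\text{with}\qquad
\frac{1+\ex\,\cE(U(0))}{I}\le S<\infty .
\end{equation}
The initial data in \eqref{avg} may be arbitrarily large. The following is our main result.

\begin{theorem}\label{thm2}
Let $\gamma>1$.
\begin{enumerate}
\item[\rm(i)] There are $h_0,C>0$, depending only on $\gamma$ and $\sigma$, such that every
statistical equilibrium with $h\le h_0$ satisfies
\begin{equation}\label{tail}
\mu(E\ge s^2)\le C\,\frac{\delta^2\max\{\delta,\kappa\}}{s^2\max\{s,\kappa\}}
\qquad\text{for all }0<s\le1 .
\end{equation}
\item[\rm(ii)] Assume \eqref{seq}. Equation \eqref{B} has a unique invariant measure
$\omega_{a,\nu}$ on the mean-zero functions in $L^2(\T)$. For any statistical equilibria $\mu_n$,
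\[
\cA_\#\mu_n\longrightarrow\omega_{a,\nu}
\]
weakly as probability measures on $L^2(\T)$ with its norm topology.
\end{enumerate}
\end{theorem}

For \eqref{NS} we have $\delta=\kappa\eps^\beta$ if $\beta\ge0$, and $\delta=\kappa\eps^{2\beta/3}$
if $\beta\le0$. Hence Theorem \ref{thm2} reads as follows.

\begin{corollary}\label{cor}
Let $\gamma>1$ and $\beta>-\frac32$, and put $\beta_*=\max\{\beta,\frac23\beta\}$. Let
$(\rho_\eps,u_\eps)$ be distributed according to a statistical equilibrium, written in the
variables of \eqref{NS}. As $\eps\to0$, the field
\[
\eps^{-\beta_*}\Big(\frac{\sqrt\gamma}{\eps}(\rho_\eps-1)+\sqrt{\rho_\eps}\,u_\eps\Big)
\]
converges in law in $L^2(\T)$. The limit is the Gaussian measure $\omega_{0,1}$ if $\beta>0$, the
viscous Burgers measure $\omega_{1,1}$ if $\beta=0$, and the inviscid Burgers measure
$\omega_{1,0}$ if $\beta<0$.
\end{corollary}

\begin{remark}
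We comment on the scope of these statements.
\begin{enumerate}
\item[(i)] If $\sigma\ne0$, then $\omega_{a,\nu}$ is not concentrated at $0$, so $\delta$ is the
true size of the Mach number. The range $\beta>-\frac32$ is exactly the range in which
$\delta\to0$. At $\beta=-\frac32$, the formal limit of \eqref{RS} is the full stochastic Euler
system.
\item[(ii)] If $a>0$, then \eqref{tail} makes $\delta^{-2}E\one_{E\le1}$ uniformly integrable.
Hence the mean energy spectrum, computed on the event $\{E\le1\}$ of probability $1-O(\delta^3)$,
converges mode by mode to that of $\omega_{a,\nu}$. For smooth nonzero noise, the layer-averaged
spectrum of $\omega_{1,0}$ is of order $k^{-2}$; see \cite{BK}.
\item[(iii)] We neither use nor prove the existence or uniqueness of invariant measures for
\eqref{RS}. The averages \eqref{avg} always exist.
\item[(iv)] The proof gives no rate of convergence, and it does not cover $\gamma=1$.
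\end{enumerate}
\end{remark}

\subsection{Techniques and key points of the analysis}
There are three main difficulties.

\diampar{The entropy condition}
We know only that the production of an entropy is bounded by the dissipation. Its sign is unknown.
We therefore prove directly that the primitive of the limit is a viscosity solution. For this we
build an entropy whose zero set stays close to the rest state and on which the flux has a sign
(Proposition \ref{prop:barrier}). Wherever its primitive is touched from below, the solution is then
of small amplitude. A minimum principle follows after mollifying at a scale between $\kappa$ and the
width of a weak shock (Proposition \ref{prop:super}). Passing to the primitive to verify an entropy
condition is an idea of De Lellis, Otto, and Westdickenberg \cite{DOW}. The correctors follow Evans
\cite{Ev}, and the sign condition on a level set resembles the $a$-contraction criterion of Kang and
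Vasseur \cite{KV}.

\diampar{Concentration of energy}
An energy of size $\delta^2$ could be carried by thin pulses of amplitude one. We exclude this with
a bilinear interaction estimate, of the type used by Golse and Perthame \cite{GP}, and a Fourier
argument in the kinetic variable (Lemma \ref{lem:conc}).

\diampar{Bounds that are uniform in the viscosity}
We show that the flow cannot stay at any energy level above $\delta^2$ without dissipating. At low
energies this follows from the finite-time limit. At moderate energies it follows from the reduction
theorem of \cite{CP}. High energies require a direct argument (Proposition \ref{prop:high}).

\subsection{Organization of the paper}
Section \ref{sec:E} contains the energy and entropy estimates, and Section \ref{sec:B} treats the
Burgers equation. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec:F} and
\ref{sec:I}. Constants may depend on $\gamma$, $\sigma$, and objects fixed during a proof. They never
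depend on $\kappa$, $\delta$, $I$, or $S$.

\section{Energy and Entropy Structure for the Navier-Stokes Equations}\label{sec:E}

By \cite[Proposition 2.1]{CCY}, problem \eqref{RS}, \eqref{BC} has a unique global pathwise
solution. Almost surely, $\rho$ is continuous and positive, $\rho\in L^\infty_{\rm loc}H^1$, and
$u\in C_tH^1_0\cap L^2_{\rm loc}H^2$. Its extension to $\T$ has the same regularity and solves the
same equations.

\subsection{Energy estimates}
Set
\[
m=\rho u,\quad \theta=\frac{\gamma-1}2,\quad c=\frac{\rho^\theta}{\theta},\quad \bar c=\frac1\theta,
\quad d=|\rho-1|+|m|,\quad D=\kappa\big(\|u_x\|^2+\|c_x\|^2\big).
\]
The rest state is $\bU=(1,0)$, and $\av m=0$ by symmetry. The energy satisfies
\begin{equation}\label{energy}
\d E+\kappa\|u_x\|^2\d t=\tfrac I2\av{\rho|\sigma|^2}\d t+\sqrt I\av{m\sigma}\d W_t .
\end{equation}
The balance of Kanel' and Bresch--Desjardins, in the stochastic form used in \cite{CGT,CCY}, is
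\[
\d\cE+D\d t=I\av{\rho|\sigma|^2}\d t+\sqrt I\av{\rho(u+\tilde u)\sigma}\d W_t .
\]
Localization, Fatou's lemma, and Doob's inequality give
\begin{equation}\label{diss}
\ex\int_0^tD\d s\le\ex\,\cE(0)+CIt,\qquad \ex\sup_{s\le t}E(s)^2\lesssim\ex E(0)^2+(It)^2 .
\end{equation}
Since $H\simeq(\rho-1)^2$ for $\rho\le2$ and $H\simeq\rho^\gamma$ for $\rho\ge2$, we have
\begin{equation}\label{ptw}
e\gtrsim\min\{d^2,d\},\qquad \rho\le2+Ce,\qquad
|\rho-1|+\rho|u|+\rho|c-\bar c|\lesssim\sqrt{(1+\rho)e},
\end{equation}
and $e\lesssim(1+\rho)(u^2+(c-\bar c)^2)$. Both $u$ and $c-\bar c$ vanish somewhere, and
$(\rho^{\gamma/2})_x=\frac\gamma2\sqrt\rho\,c_x$. Therefore
\begin{equation}\label{poinc}
E\lesssim\|u_x\|^2+\|c_x\|^2,\qquad
\|\rho\|_{L^\infty}^{1/2}\le\|\rho\|_{L^\infty}^{\gamma/2}\lesssim1+\|c_x\| .
\end{equation}

\subsection{Weak entropies}
Let $\lambda=\frac{1-\theta}{2\theta}>-\frac12$. We denote by $\M$ the average over independent
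variables $s,s'$, each with probability density proportional to $(1-s^2)_+^\lambda$. Write $v=u+cs$
and $v'=u+cs'$. The weak entropy pairs of the Euler equations are \cite{LPT}
\[
\eta^\psi=\rho\,\M\psi(v),\qquad
q^\psi=\rho\,\M\big((u+\theta cs)\psi(v)\big)=\theta\eta^{v\psi}+(1-\theta)u\eta^\psi .
\]
Equivalently, $\eta^\psi=\int\psi\chi_U\d v$ with $\chi_U(v)=C_\gamma(c^2-(v-u)^2)_+^\lambda$. The
choices $\psi=1$ and $\psi=v$ give $(\rho,m)$ and $(m,\rho u^2+p)$. The commutator of two pairs is
\begin{equation}\label{comm}
B(\psi_1,\psi_2):=\eta^{\psi_1}q^{\psi_2}-\eta^{\psi_2}q^{\psi_1}
=\theta\rho^2\,\M\big(\psi_1(v)\psi_2(v')(v'-v)\big).
\end{equation}

We call a smooth $\psi$ \emph{admissible} if
$|\psi|_*:=|\psi(0)|+\|\psi'\|_{L^\infty}+\|\psi''\|_{L^\infty}<\infty$. By \eqref{ptw},
\begin{equation}\label{etab}
|\eta^\psi-\eta^\psi(\bU)|\lesssim|\psi|_*\sqrt{(1+\rho)e},\qquad
|\eta^\psi|+|q^\psi|\lesssim|\psi|_*(1+e).
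\end{equation}
In particular, if $\eta^\psi$ has zero gradient at $\bU$, then so does $q^\psi$, and both differ
from their values at $\bU$ by $O(e)$. For generators in $C_c^\infty(\R)$ we have
\begin{equation}\label{cpt}
|\eta^\psi|\lesssim\rho,\qquad |q^\psi|\lesssim\rho(1+c),\qquad |B(\psi_1,\psi_2)|\lesssim\rho^2 .
\end{equation}
These three functions are then continuous on $\HH=\{(\rho,m):\rho\ge0\}$.

The derivative of $\eta^\psi$ in $m$ is $\eta^\psi_m=\M\psi'(v)$. It\^o's formula gives
\begin{equation}\label{entbal}
\d\eta^\psi+(q^\psi-\kappa\eta^\psi_mu_x)_x\d t=r^\psi\d t+\sqrt I\,\eta^{\psi'}\sigma\d W_t,
\qquad r^\psi=-\kappa(\eta^\psi_m)_xu_x+\tfrac I2\eta^{\psi''}|\sigma|^2 .
\end{equation}
As in \cite{CP}, $|(\eta^\psi_m)_x|\le|\psi|_*(|u_x|+|c_x|)$, so that
$\av{|r^\psi|}\lesssim|\psi|_*(D+I)$.

\subsection{The interaction estimate}
Define
\[
\cT(\psi_1,\psi_2)=\av{B(\psi_1,\psi_2)}-\av{\eta^{\psi_1}}\av{q^{\psi_2}}
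+\av{\eta^{\psi_2}}\av{q^{\psi_1}} .
\]
This is a difference of two spatial covariances. It does not change when constants are added to the
entropies or the fluxes. For a functional $f$ and a set of states $A$, put
\begin{gather*}
\ex_Sf=\frac1S\,\ex\int_0^Sf(U(t))\d t,\\
\er_S(A)=\ex_S\big((D+I)\one_A\big)+\frac1S\sum_{t\in\{0,S\}}\ex\big(\min\{E,1\}\one_A\big)(U(t)).
\end{gather*}
A functional $\Phi$ is a \emph{slow weight on $A$} if $\d\Phi=b\d t+g\d W_t$ along solutions, with
\[
|\Phi|\lesssim\one_A,\qquad |b|\lesssim(D+I)\one_A,\qquad |g|_{\ell^2}\lesssim\sqrt I\,\one_A .
\]
By \eqref{energy}, if $\phi\in C_c^\infty(\R)$, then $\phi(E/L^2)$ is a slow weight on
$\{E/L^2\in\operatorname{supp}\phi\}$, uniformly in $L\ge1$. By \eqref{entbal}, it remains one when
multiplied by a $C_b^2$ function of finitely many $\av{\eta^\psi}$ with admissible $\psi$.

\begin{lemma}\label{lem:int}
Let $L\ge1$, let $\Phi$ be a slow weight on $A\subset\{E\le8L^2\}$, and let $|\psi_i|_*\le1$ for
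$i=1,2$. Put $\Lambda_i=1$ if $\|\psi_i\|_{L^\infty}\le1$, and $\Lambda_i=L$ otherwise. Then
\[
\big|\ex_S\big(\Phi\,\cT(\psi_1,\psi_2)\big)\big|\lesssim\Lambda_1\Lambda_2\,\er_S(A).
\]
\end{lemma}

\begin{proof}
Let $\eta_i=\eta^{\psi_i}$ and $Q=\av{\eta_2\,\pin\eta_1}$. On $A$ we have
$\av{|\eta_i|}\lesssim\Lambda_i$ and $|Q|\lesssim\min\{E,\Lambda_1\Lambda_2\}$, by \eqref{etab}. We
compute $\d Q$ from \eqref{entbal}. After an integration by parts, the fluxes $q^{\psi_i}$ contribute
exactly $\cT(\psi_1,\psi_2)\d t$. The terms $r^{\psi_i}$ and the It\^o cross term contribute
$O(\Lambda_1\Lambda_2(D+I))\d t$. The viscous fluxes contribute at most
$\kappa\|u_x\|\sum_i\|\eta_i-\av{\eta_i}\|\d t$. By \eqref{etab} and \eqref{poinc}, using
$|\eta_i|\le\rho$ when $\|\psi_i\|_{L^\infty}\le1$,
\[
\|\eta_i-\av{\eta_i}\|\lesssim(1+\|c_x\|)\min\{\sqrt E,\Lambda_i\}
\lesssim\Lambda_i(\|u_x\|+\|c_x\|).
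\]
So on $A$ the drift of $Q$ is $\cT+O(\Lambda_1\Lambda_2(D+I))$, and its diffusion coefficient is
$O(\Lambda_1\Lambda_2\sqrt I)$. It\^o's formula for $\Phi Q$ on $[0,S]$ gives the claim.
\end{proof}

The next lemma bounds the contribution of very fast or very dense gas. Fix $l_0\ge1$ so large that
$|u|+c\ge l_0$ implies $|u|\ge1$ or $\rho\ge2$, and that $c\ge l_0/2$ implies $\rho\ge2$. For
$l\ge l_0$, let $\one_l$ be the indicator of $\{|u|+c\ge l\}$ and set
\[
N_l=\av{\rho\one_l},\qquad E_l=\av{\rho(u^2+c^2)\one_l},\qquad
Y_l=\av{(\rho^{\gamma+1}+\rho u^2)\one_l}.
\]
Then $l^2N_l\lesssim E_l\lesssim\min\{E,Y_l\}$. Fix a smooth nondecreasing $\vartheta$ with
$\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$, and put
$\vartheta_l(v)=\vartheta(v/l)$.

\begin{lemma}\label{lem:tail}
Let $\psi_l(v)=v\,\vartheta_{3l}(|v|)$. There is $C>0$, independent of $l\ge l_0$, such that
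\[
Y_{12l}\le C\,\cT(\vartheta_l,v\vartheta_l)-2\,\cT(1,\psi_l)+O(N_lE_l),
\]
and the implied constant is also independent of $l$.
\end{lemma}

\begin{proof}
By \eqref{comm},
$B(\vartheta_l,v\vartheta_l)=\frac\theta2\rho^2\M(\vartheta_l(v)\vartheta_l(v')(v-v')^2)\ge0$.
If $u\ge0$ and $u+c\ge3l$, then $v\ge2l$ for $s\ge\frac23$, so this commutator is
$\gtrsim\rho^2c^2\simeq\rho^{\gamma+1}$. By reflection symmetry and the Cauchy--Schwarz inequality,
\[
\av{\rho^{\gamma+1}\one_{3l}}\lesssim\av{B(\vartheta_l,v\vartheta_l)}
=\cT(\vartheta_l,v\vartheta_l)+O(N_lE_l).
\]
For any odd nondecreasing $\psi$ we have
\begin{equation}\label{odd}
q^\psi=u\eta^\psi+\theta\rho c\,\M(s\psi(v))\ge u\eta^\psi\ge0 .
\end{equation}
If $u\ge6l$, then $\psi_l(u+c|s|)+\psi_l(u-c|s|)\ge u$. Hence
$2q^{\psi_l}\ge\rho u^2\one_{|u|\ge6l}$. If $|u|+c\ge12l$ and $|u|<6l$, then
$\rho u^2\le\rho c^2\lesssim\rho^{\gamma+1}$. It follows that
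$Y_{12l}\le C\av{\rho^{\gamma+1}\one_{3l}}+2\av{q^{\psi_l}}$. Finally,
$\av{q^{\psi_l}}=\av{B(1,\psi_l)}-\cT(1,\psi_l)$, and
\[
B(1,\psi_l)=\tfrac\theta2\rho^2\M\big((\psi_l(v')-\psi_l(v))(v'-v)\big)
\lesssim\rho^{\gamma+1}\one_{3l}.\qedhere
\]
\end{proof}

\section{Analysis of the Burgers Equation}\label{sec:B}

Let $a,\nu\ge0$ with $\max\{a,\nu\}=1$, and put
\[
\alpha_0=\frac{1+\theta}2=\frac{\gamma+1}4,\qquad \alpha_1=\frac{1-\theta}2,\qquad \alpha=a\alpha_0 .
\]
We define the solution of \eqref{B} by $V=G_y+\xi$, where $G$ is the viscosity solution of
\begin{equation}\label{HJ}
G_\tau+\frac\alpha2(G_y+\xi)^2=\frac\nu2(G_{yy}+\xi_y),\qquad G(0)=\pin V_0 .
\end{equation}
For $\nu=0$, this is the entropy solution studied in \cite{EKMS}.

\subsection{Viscosity solutions}
Let $G(0)\in C(\T)$ and $\xi\in C([0,T];C^1(\T))$. We use the following standard facts.
\begin{enumerate}
\item[(B1)] The comparison principle holds for continuous viscosity sub- and supersolutions of
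\eqref{HJ}. Both notions are stable under locally uniform convergence of the functions and the
coefficients. There is a unique solution, and it depends continuously on $(G(0),\xi)$ in the uniform
norm. See \cite{CIL}.
\item[(B2)] If $\alpha>0$, then $G_y$ is locally bounded for $\tau>0$, and \eqref{HJ} holds in
distributions. For $\nu=0$, this follows from the Lax--Oleinik formula with Lagrangian
$\dot X^2/(2\alpha)-\dot X\xi(\tau,X)$, which shows that $G$ is locally Lipschitz. For $\nu>0$, the
function $\exp(-\alpha G/\nu)$ solves a linear parabolic equation with bounded coefficients.
\item[(B3)] If $\xi=0$, then $\operatorname{osc}G(\tau)\to0$ as $\tau\to\infty$. For $\nu>0$, the
norm $\|V(\tau)\|$ is strictly decreasing as long as it is positive. For $\nu=0$, the Hopf--Lax
formula gives $|V|\le(\alpha_0\tau)^{-1}\le2/\tau$.
\end{enumerate}

\subsection{Long-time behavior}
By (B1), $\pin V$ is a Feller process on the mean-zero functions in $C(\T)$. The next statement is
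classical for smooth noise \cite{Sin,EKMS,BK}. We include the short proof under our assumptions.

\begin{proposition}\label{prop:uniq}
This process has at most one invariant probability measure.
\end{proposition}

\begin{proof}
Start two solutions from two invariant measures and drive them with the same noise. The time
averages of their joint law have fixed marginals, so they are tight. Any limit point is an invariant
coupling. Under this coupling $\operatorname{osc}(G^1-G^2)$ is stationary in time, and it is
nonincreasing by comparison. It is therefore almost surely constant.

Now take any pair of initial data for which this oscillation is positive. By (B3), it is strictly
smaller at some later time when $\xi=0$. By (B1) the same holds with positive probability, because
$0$ lies in the support of the centered Gaussian process $\xi$. Hence the invariant coupling is
carried by the diagonal.
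\end{proof}

The existence of an invariant measure on $L^2(\T)$ will follow in Section \ref{sec:end}.

\section{Finite-Time Convergence: Proof of Theorem \ref{thm1}}\label{sec:F}

We prove a slightly more general statement, which Section \ref{sec:I} needs. In this section,
$h,a,\nu$ are defined from $(\delta,\kappa)$ as in \eqref{param} and satisfy \eqref{seq}, but the
noise may be weaker. We usually omit the index $n$ from $\delta,\kappa,h,I,U$. For a fixed $T>0$ we
assume that
\begin{equation}\label{hyp}
I\le\delta^2h,\qquad \frac I{\delta^2h}\to\varsigma^2,\qquad
\delta^{-2}E(0)\text{ is tight},\qquad \ex\int_0^{T/h}D\d t\lesssim\delta^2 .
\end{equation}
Write $\cA_n(\tau,y)=\cA(U_n(\tau/h))(y+\tau/h)$.

\begin{proposition}\label{prop:fin}
Under \eqref{hyp}, the laws of $\pin\cA_n(0)$ are tight in $C(\T)$. Along any subsequence on which
they converge,
\[
\big(\pin\cA_n(0),\ \cA_n,\ \delta^{-2}E(\cdot/h)\big)\longrightarrow
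\big(\pin V_0,\ V,\ \tfrac12\|V(\cdot)\|^2\big)
\]
in law in $C(\T)\times L^2((0,T)\times\T)\times L^1(0,T)$. Here $V$ solves \eqref{B} with noise
$\varsigma\xi$ independent of $V_0$.
\end{proposition}

By \eqref{diss}, Theorem \ref{thm1} is a special case.

\subsection{Absence of concentrations}

\begin{lemma}\label{lem:conc}
Under \eqref{hyp}, for every $r>0$,
\begin{equation}\label{conc}
\frac h{\delta^2}\int_0^{T/h}\av{(1+\rho^{\gamma+1}+\rho u^2)\one_{d\ge r}}\d t\longrightarrow0
\end{equation}
in probability.
\end{lemma}

\begin{proof}
We may assume $E(0)\le R\delta^2$ for a fixed $R$, by replacing the initial datum with $\bU$ on the
complementary event. The proof has three steps.

\smallskip
1. Let $S=T/h$ and $\Phi=\phi(E)$, where $0\le\phi\le1$, $\phi=1$ on $[0,1]$, and $\phi=0$ on
$[2,\infty)$. By \eqref{diss} and \eqref{hyp}, we have $\ex\sup_{t\le S}E^2\lesssim\delta^4$, and the
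total mass of $\er_S$ is $O(h\delta^2)$. In particular $\Phi\equiv1$ with probability tending to one.
Define measures on $\HH$ by
\[
\int f\d\pi_n=\delta^{-2}\,\ex_S\big(\Phi\av{f(U)}\big).
\]
Then $\int e\d\pi_n\lesssim1$, and Lemmas \ref{lem:int} and \ref{lem:tail} give
\begin{equation}\label{pitail}
\int(\rho^{\gamma+1}+\rho u^2)\one_{12l_0}\d\pi_n\lesssim h+\delta^2\longrightarrow0 .
\end{equation}
Let $\pi$ be a vague limit point of $\pi_n$ on $\HH\setminus\{\bU\}$. By \eqref{pitail}, it suffices
to prove that $\pi=0$. The measure $\pi$ satisfies $\int d^2\d\pi<\infty$. It is carried by the
compact set $\mathcal K=\{\rho>0,\ |u|+c\le12l_0\}\cup\{(0,0)\}$.

Let $\psi_1,\psi_2\in C_c^\infty$ generate pairs $(\eta_i,q_i)$ with $\nabla\eta_i(\bU)=0$. With
bars denoting values at $\bU$, put
\[
\mathcal C=(\eta_1-\bar\eta_1)(q_2-\bar q_2)-(\eta_2-\bar\eta_2)(q_1-\bar q_1).
\]
Then $\cT(\psi_1,\psi_2)=\av{\mathcal C}+O(E^2)$. Also $\mathcal C=O(d^4)$ near $\bU$, and
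$|\mathcal C|\lesssim1+\rho^{\gamma+1}$ by \eqref{cpt}. Lemma \ref{lem:int} and \eqref{pitail}
therefore yield
\begin{equation}\label{lintar}
\int\mathcal C\d\pi=0 .
\end{equation}

2. Let $\mathcal D=C_c^\infty(\R\setminus\{\pm\bar c\})$. On $\mathcal D$, the functionals
$\eta^\psi(\bU)$ and $q^\psi(\bU)$ are integrals against $\chi_{\bU}$ and $\theta v\chi_{\bU}$. The
components of $\nabla\eta^\psi(\bU)$ are combinations of the integrals against
$\lambda\chi_{\bU}/(\bar c\pm v)$. The nonzero functions among these four are linearly independent,
and all are smooth away from $\pm\bar c$.

Fix a real $\varphi\in\mathcal D$. We can then find finitely many $\varphi_j\in\mathcal D$ and
Schwartz functions $\beta_j(k)$ such that all four functionals vanish on
\[
\psi_k=\varphi\,\mathrm e^{ikv}-\sum_j\beta_j(k)\varphi_j .
\]
Write $\eta_k=\eta^{\psi_k}$. For $U$ near $\bU$, the kernel $\chi_U(v)$ is smooth in $(U,v)$ on the
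supports of $\varphi$ and $\varphi_j$. Hence $|\eta_k|\lesssim d^2$ on $\mathcal K$, uniformly in
$k$. By the Riemann--Lebesgue lemma and dominated convergence,
\[
N(k):=\int|\eta_k|^2\d\pi\longrightarrow0\qquad\text{as }k\to\infty .
\]
We have $\partial_k\psi_k=iv\psi_k+r_k$, where $\|r_k\|_{L^\infty}$ decays faster than any power of
$k$. Thus
\[
B(\Re\psi_k,\Im\psi_k)=\theta\Im\big(\overline{\eta_k}\,\eta^{v\psi_k}\big)
=-\frac\theta2\,\partial_k|\eta_k|^2+\theta\Re\big(\overline{\eta_k}\,\eta^{r_k}\big).
\]
The left side has zero integral by \eqref{lintar}. So $N'$, and hence $N$, decays faster than any
power of $k$. By Fubini's theorem, $\int_0^\infty k^j|\eta_k(U)|^2\d k<\infty$ for all $j$ and
$\pi$-almost every $U$. Up to a rapidly decaying term, $\eta_k(U)$ is the Fourier transform of the
real function $\varphi\chi_U$. This function is therefore smooth.

\smallskip
3. Using countably many $\varphi$, we find that $\chi_U$ is smooth away from $\pm\bar c$ for
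$\pi$-almost every $U$. If $\rho>0$, then $\chi_U$ is singular at both points $u\pm c$, which forces
$U=\bU$. Hence $\pi$ is a multiple of the Dirac mass at $(0,0)$. Choose $\psi_i\in\mathcal D$ with
$\nabla\eta_i(\bU)=0$, $(\bar\eta_1,\bar q_1)=(1,0)$, and $(\bar\eta_2,\bar q_2)=(0,1)$. Then
$\mathcal C(0,0)=1$, and \eqref{lintar} gives $\pi=0$.
\end{proof}

\subsection{A barrier entropy}
The Riemann invariants $w=u+c-\bar c$ and $z=u-c+\bar c$ are smooth coordinates on $\{\rho>0\}$ that
vanish at $\bU$. For an admissible $\psi$, we call
\[
\eta=\eta^\psi-\eta^\psi(\bU),\qquad F=q^\psi-q^\psi(\bU)-\eta
\]
a \emph{normalized pair}. The function $F$ is the flux in the frame moving at the sound speed. The
characteristic speeds are $u\pm\theta c$, so
\begin{equation}\label{Fwz}
F_w=(\alpha_0w+\alpha_1z)\,\eta_w,\qquad F_z=(-2+\alpha_1w+\alpha_0z)\,\eta_z .
\end{equation}
The entropies $\eta_\pm=m\pm(\rho-1)$ satisfy $\eta_+=w+O(d^2)$ and $\eta_-=z+O(d^2)$ near $\bU$.

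\begin{proposition}\label{prop:barrier}
For each $b\in(0,1]$ there are a normalized pair $(\eta,F)$ and constants $c_b,C_b>0$ with the
following properties.
\begin{enumerate}
\item[\rm(i)] Near $\bU$, $\ \eta=w+O(d^2)$ and $F=\frac{\alpha_0}2w^2+\alpha_1wz-bz^2+O(d^3)$.
\item[\rm(ii)] $\eta\ge c_b\rho-C_b$, and $\{|\eta|\le c_b\}\subset\{d\le\frac12\}$.
\item[\rm(iii)] On the set $\{|\eta|\le c_b\}$,
\[
F\le\frac{\alpha_0}2\eta^2+\alpha_1\eta z+C_b|\eta|^3-c_b\big((w-\eta)^2+z^2\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We flatten the energy in the $z$ direction at a small scale $r$, and then tilt it in the $w$
direction.

\smallskip
1. Take an admissible $\psi_*$ that equals $v^2/2$ for $|v|\le L_0$ and is at least $L_0|v|/2$ for
$|v|\ge L_0$. Put $\eta_*=\eta^{\psi_*}-\frac{\rho}{\gamma-1}+\frac1\gamma$. Then $\eta_*=e$ on
$\{|u|+c\le L_0\}$. Off this set, $\M\psi_*(v)\gtrsim L_0(|u|+c)$. For large $L_0$ we conclude that
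$\eta_*\gtrsim\min\{d^2,d\}$ everywhere, and that $4\eta_*=w^2+z^2+O(d^3)$ near $\bU$.

\smallskip
2. Let $\psi_0\ne0$ be real, with Fourier transform in $C_c^\infty(\R\setminus\{0\})$, and put
$\psi_r(v)=r^{1-\lambda}\psi_0((v+\bar c)/r)$. We have
$|\M\mathrm e^{iks}|\lesssim(1+|k|)^{-\lambda-1}$ and $\rho\simeq c^{2\lambda+1}$. Hence, for $r\le1$,
\begin{equation}\label{psir}
|\eta^{\psi_r}|\lesssim r^{1-\lambda}\rho\,(1+c/r)^{-\lambda-1}\lesssim r^2(r+c)^\lambda
\lesssim r^{3/2}(1+\rho).
\end{equation}
Write $(w,z)=r(w',z')$. Since $\psi_0$ is a Schwartz function, a change of variables gives
\[
r^{-2}\eta^{\psi_r}=C\rho c^{-\lambda-1}\int_0^{2c/r}\psi_0(z'+s)\,s^\lambda\Big(2-\frac{rs}c\Big)^\lambda\d s
=g(z')+O(r)
\]
in $C^4_{\rm loc}$ of $(w',z')$, where $g(z')=C'\int_0^\infty\psi_0(z'+s)s^\lambda\d s$. The map
$\psi_0\mapsto g$ is a Fourier multiplier that is smooth and nonzero away from the origin. So $g$ is
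a nonzero real-analytic Schwartz function. After translating $\psi_0$ and multiplying it by a
constant, we may assume $\min g''=g''(0)=-2$. Then
\[
A(z')=z'^2+g(z')-g(0)-g'(0)z'
\]
is convex, analytic, and not identically zero. It satisfies $A(0)=A'(0)=A''(0)=0$, and $A>0$ away
from $0$.

\smallskip
3. Define
\[
r\eta=4a_0\eta_*+\eta^{\psi_r}-\eta^{\psi_r}(\bU)+ra_+\eta_++ra_-\eta_- .
\]
Choose the coefficients so that $\eta_w=1$, $\eta_z=0$, and $\eta_{zz}=b$ at $\bU$. By Step 2 this
gives $a_+=1+O(r)$, $a_-=-g'(0)+O(r)$, and $a_0=1+O(r)$. Property (i) follows from \eqref{Fwz}.

Use the bound $r^2(r+c)^\lambda$ in \eqref{psir} for $d\le\frac12$, and the last bound in
\eqref{psir} for $d\ge\frac12$. We obtain $C_0$ such that, for small $r$,
\[
r\eta\gtrsim\min\{d^2,d\}\qquad\text{whenever }d\ge C_0r .
\]
This gives (ii) once $r$ is fixed. It also confines the zero set of $\eta$ to a bounded set of
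$(w',z')$ that does not depend on $r$.

\smallskip
4. We claim that $F<0$ on $\{\eta=0\}\setminus\{\bU\}$ for small $r$. By Step 2 and \eqref{Fwz},
\[
r^{-1}\eta=w'+w'^2+A(z')+O(r),\qquad r^{-1}F=-2A(z')+r\cR(w',z'),
\]
where $\cR$ is bounded in $C^3_{\rm loc}$ uniformly in $r$. Moreover,
\[
\cR(w',0)=\alpha_0\big(\tfrac12w'^2+\tfrac23w'^3\big)+O(r),\qquad
\cR=\tfrac{\alpha_0}2w'^2+\alpha_1w'z'-bz'^2+O(|w'|^3+|z'|^3).
\]
Fix $z_1>0$ small compared with $b$, and then take $r$ small. Consider a zero of $\eta$. If
$|z'|\ge z_1$, the term $-2A(z')$ dominates and $F<0$. If $|z'|\le z_1$, then $w'$ is close to $-1$
or to $0$. In the first case $\cR$ is close to $-\alpha_0/6$. In the second case
$r^{-1}\eta=w'+O(w'^2+z'^2)$ gives $|w'|\lesssim z'^2$, so that $\cR=-bz'^2+O(|z'|^3)$. This is
negative unless $w'=z'=0$. Since $A\ge0$, the claim follows.

Fix such an $r$. Near $\bU$, property (iii) follows from (i) and $w=\eta+O(\eta^2+z^2)$. Outside a
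neighborhood of $\bU$, the claim and compactness show that $F$ is bounded above by a negative
constant wherever $|\eta|$ is small enough. So (iii) holds for small $c_b$.
\end{proof}

\subsection{Reduction to a pathwise statement}\label{sec:path}
Let $\zeta$ solve $\d\zeta=-\zeta\d t+\sqrt I\sigma\d W_t$ with $\zeta(0)=0$. It is odd in $x$.
Summing over unit time intervals gives
$\ex\sup_{t\le T/h}\|\zeta\|_{H^2}^4\lesssim I^2/h\le h\delta^4$. Set
\[
\xi_n(\tau,y)=\frac{\sqrt I}\delta\int_0^{\tau/h}\sigma(y+t)\d W_t,\qquad
\hat\xi_n(\tau,y)=\frac1\delta\int_0^{\tau/h}(\zeta-\zeta_x)(t,y+t)\d t .
\]
Then $\xi_n-\hat\xi_n=\delta^{-1}\zeta(\tau/h,y+\tau/h)$. The process $\xi_n$ is a Gaussian
martingale independent of $\mathcal F_0$. By averaging over the fast translation, the covariances of
its Fourier coefficients converge to those of $\varsigma\xi$. Its high modes are uniformly small in
$H^2$ by Doob's inequality. Hence $\xi_n\to\varsigma\xi$ in law in $C([0,T];H^2)$.

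By \eqref{ptw}, for every interval $\mathcal I\subset\T$,
\begin{equation}\label{equi}
\int_{\mathcal I}\big(|\rho-1|+|m|+\sqrt\rho|u|\big)\d x\lesssim\sqrt E\,(|\mathcal I|+E)^{1/2},
\qquad \av{|m-\sqrt\rho\,u|}\lesssim E .
\end{equation}
This proves the tightness of $\pin\cA_n(0)$.

We now pass to a subsequence and apply Skorokhod's theorem to the quantities below, carrying copies
of $(U_n,\zeta)$ to the new probability space. By \eqref{diss}, \eqref{hyp}, and Lemma
\ref{lem:conc}, we may assume that almost surely
\begin{enumerate}
\item[(P1)] $\sup_{t\le T/h}E+\int_0^{T/h}D\d t\le M\delta^2$, with $M$ independent of $n$;
\item[(P2)] $\sup_{t\le T/h}\|\zeta\|_{H^2}=o(\delta)$, and $\hat\xi_n$ converges in
$C([0,T];H^2)$;
\item[(P3)] \eqref{conc} holds for every $r>0$;
\item[(P4)] $\pin\cA_n(0)\to\pin V_0$ uniformly.
\end{enumerate}
For the rest of this section we fix such a realization and denote the limit of $\hat\xi_n$ by $\xi$.
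Constants may depend on the realization. We show that $\cA_n\to G_y+\xi$, where $G$ solves
\eqref{HJ}. Since this limit is unique, we may extract subsequences freely.

Put $\hu=u-\zeta$ and $\hU=(\rho,\hu)$. From now on, $w,z,d,e$ and all entropy pairs are evaluated at
$\hU$. We still have $\av e\lesssim\delta^2$, and (P3) holds for $\hU$. Functions of $(t,x)$ are
regarded as functions of $(\tau,y)=(ht,x-t)$.

Let $(\eta,F)$ be the pair of Proposition \ref{prop:barrier}. With $\eta_\rho$ and $\eta_u$ taken in
the variables $(\rho,\hu)$, a direct computation gives
\begin{equation}\label{hatent}
(\partial_t+\partial_x)\eta+(F+\zeta\eta-\kappa\eta_mu_x)_x
=(\eta-\rho\eta_\rho)\zeta_x+\eta_u(\zeta-u\zeta_x)-\kappa(\eta_m)_xu_x .
\end{equation}
The functions $\eta-\rho\eta_\rho+1$ and $\eta_u-1$ vanish at $\bU$ and are
$O(1+\rho(1+|\hu|+c))$. They are therefore $O(\sqrt{(1+\rho)e})$. So the right side of
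\eqref{hatent} equals $\zeta-\zeta_x$ up to a term of size $O(D)+o(\delta^2)$ in $L^1(\T)$. Since
$\eta_m$ is Lipschitz in $(\hu,c)$, we also have
\begin{equation}\label{etam}
\kappa\av{|(\eta_m-1)u_x|}\le CD+o(\delta^2).
\end{equation}
Define the potential
\[
G_n^b=\frac1\delta\,\pin\eta-\frac1\delta\int_0^{\tau/h}\av F\d t-\pin\hat\xi_n .
\]
Applying $\pin$ to \eqref{hatent}, we find, uniformly in $(\tau,y)$,
\begin{equation}\label{pot}
\delta h\,\partial_\tau G_n^b=-F-\zeta\eta+\kappa\eta_mu_x+O(D)+o(\delta^2).
\end{equation}

Let $V_n=\delta^{-1}\eta_+$. Since $\eta-\eta_+=O(e)$, we have
$\delta^{-1}\pin\eta-\pin V_n\to0$ uniformly. We know that $F=O(e)$, and by (P1)
\begin{equation}\label{ux}
\int_0^T\|\delta^{-1}u_x\|^2+\|\delta^{-1}c_x\|^2\d\tau\lesssim\nu_n^{-1},\qquad
\int_0^T\frac D{\delta h}\d\tau\lesssim\delta .
\end{equation}
Hence $\av{|G^b_n(\tau)-G^b_n(\tau')|}\lesssim|\tau-\tau'|^{1/2}+o(1)$. By \eqref{equi} and the
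Arzel\`a--Ascoli theorem, along a subsequence and for all $b\in\{1,\frac12,\frac13,\dots\}$,
\[
\pin V_n\to\pin V,\qquad G_n^b\to G^b\qquad\text{uniformly on }[0,T]\times\T .
\]
Here $G^b_y=V-\xi$ and $G^b(0)=\pin V_0$.

\subsection{The minimum principle}

\begin{proposition}\label{prop:super}
Each $G^b$ is a viscosity supersolution of \eqref{HJ} on $(0,T)\times\T$.
\end{proposition}

\begin{proof}
Let $\varphi$ be smooth, and let $G^b-\varphi$ have a strict local minimum at $(\tau_0,y_0)$. Put
$P=(\varphi_y+\xi)(\tau_0,y_0)$. Suppose, for a contradiction, that
\[
2\iota:=-\Big(\varphi_\tau+\frac\alpha2P^2-\frac\nu2(\varphi_{yy}+\xi_y)\Big)(\tau_0,y_0)>0 .
\]

1. \emph{The corrected potential.} Let $K=h^{-1/2}$ and $\ell=K\kappa\le h^{1/2}$. Denote by $f_\ell$
the convolution in $y$ with a standard nonnegative mollifier supported in $[-\ell,\ell]$. Put
\[
\Omega(\tau)=K(D+\kappa\delta^2).
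\]
By the Cauchy--Schwarz inequality, $\hu$ and $c$ oscillate by $O(\sqrt\Omega)$ on any interval of
length $2\ell$, and
\begin{equation}\label{grad}
\kappa\big(|u_x|+|c_x|+|\zeta_x|\big)_\ell\lesssim K^{-1}\sqrt\Omega .
\end{equation}
By (P1), $\int_0^T\Omega\d\tau\lesssim Kh\delta^2$. The choice of $K$ therefore gives
\begin{equation}\label{small}
\frac1{\delta h}\int_0^T\big(\Omega+K^{-2}\sqrt\Omega\,\big)\d\tau
\lesssim K\delta+K^{-3/2}h^{-1/2}\lesssim h^{1/4}.
\end{equation}

Fix $J\in C_c^\infty((0,\infty))$ with $J(\rho)=\rho-1$ near $1$, and define
\[
\Gamma_n=\Big(G_n^b-\alpha_1P\,\pin\rho+\frac{\kappa}{2\delta}J(\rho)\Big)_\ell .
\]
We have $|\pin\rho|\lesssim\delta$ and
$|J(\rho)_\ell|\lesssim\ell^{-1/2}\|J(\rho)\|\lesssim\ell^{-1/2}\delta$. Hence $\Gamma_n\to G^b$
uniformly. By \eqref{pot} and the continuity equation,
\begin{equation}\label{Gam}
\delta h\,\partial_\tau\Gamma_n
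=\big(-F-\zeta\eta+\alpha_1\delta P(m-\rho+1)+\mathcal V\big)_\ell+O(\Omega)+o(\delta^2),
\end{equation}
where $\mathcal V=\kappa\eta_mu_x+\frac\kappa2J'(\rho)(\rho-m)_x$.

Let $\epsilon\in(0,1)$, to be chosen below. Take a rectangle
$[\tau_1,\tau_0]\times[y_0-s,y_0+s]$ on which $G^b-\varphi$ is minimal only at $(\tau_0,y_0)$, and on
which $\varphi_\tau$, $\varphi_y+\xi$, and $\varphi_{yy}+\xi_y$ oscillate by less than $\epsilon$. If
$\tau_1$ is close to $\tau_0$ and $n$ is large, then
\[
g_n(\tau)=\min_{|y-y_0|\le s}(\Gamma_n-\varphi)(\tau,y),\qquad \tau_1\le\tau\le\tau_0,
\]
is attained at an interior point $y_*$. Since $\Gamma_n\in W^{1,1}(0,T;C(\T))$, the function $g_n$ is
absolutely continuous, and $g_n'(\tau)=\partial_\tau(\Gamma_n-\varphi)(\tau,y_*)$ for almost every
$\tau$. We shall prove that, for a suitable $\epsilon$ and large $n$,
\begin{equation}\label{claim}
\delta h\,g_n'\ge\iota\,\delta h-C\big(\Omega+K^{-2}\sqrt\Omega\,\big)\qquad\text{almost everywhere}.
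\end{equation}
By \eqref{small}, this gives $\lim g_n(\tau_0)\ge\lim g_n(\tau_1)+\iota(\tau_0-\tau_1)$, which
contradicts the minimality of $(\tau_0,y_0)$.

\smallskip
2. \emph{The state at the minimum.} At $y_*$, the first and second order conditions read
\begin{align}
\eta_\ell&=\av\eta+\delta\big(\varphi_y+(\hat\xi_n)_\ell\big)+\alpha_1\delta P(\rho_\ell-1)
-\tfrac\kappa2\partial_yJ(\rho)_\ell,\label{first}\\
\partial_y\eta_\ell&\ge\delta\big(\varphi_{yy}+\partial_y(\hat\xi_n)_\ell\big)
+\alpha_1\delta P\,\partial_y\rho_\ell-\tfrac\kappa2\partial_y^2J(\rho)_\ell .\label{second}
\end{align}
Here $\av\eta=O(\delta^2)$. By \eqref{grad} and the boundedness of $J$,
\begin{equation}\label{Jb}
\kappa|\partial_yJ(\rho)_\ell|\lesssim K^{-1}\min\{1,\sqrt\Omega\},\qquad
\kappa^2|\partial_y^2J(\rho)_\ell|\lesssim K^{-2}\sqrt\Omega .
\end{equation}
Since $\eta\ge c_b\rho-C_b$, identity \eqref{first} shows first that $\rho_\ell(y_*)\lesssim1$, and
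then that $|\eta_\ell(y_*)|\lesssim\delta+K^{-1}$. By continuity, the interval
$\mathcal I=[y_*-\ell,y_*+\ell]$ contains a point where $\eta=\eta_\ell(y_*)$. Let $(w_*,z_*)$ be
the state at that point. For large $n$ it lies in $\{|\eta|\le c_b\}$, and hence in
$\{d\le\frac12\}$.

Fix $\Omega_0>0$ so small that, when $\Omega\le\Omega_0$, all values of $\hU$ on $\mathcal I$ lie in
a fixed compact subset of $\{\rho>0\}$.

\smallskip
3. \emph{Times with $\Omega>\Omega_0$.} On $\mathcal I$ we have $|\hu|+c\lesssim1+\sqrt\Omega$, so
$|F|+|\eta|+|m|\lesssim(1+\rho)(1+\Omega)$. Since $\rho_\ell(y_*)\lesssim1$, \eqref{grad} shows that
the right side of \eqref{Gam} is $O(1+\Omega)=O(\Omega)$. This gives \eqref{claim}.

\smallskip
4. \emph{Times with $\Omega\le\Omega_0$.} All mollified quantities are evaluated at $y_*$. Put
$X^2=(w_*-\eta_\ell)^2+z_*^2$, which is bounded. Then
$|\rho_\ell-1|\lesssim|\eta_\ell|+X+\sqrt\Omega$. So \eqref{first} and \eqref{Jb} give
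\begin{equation}\label{etaP}
\eta_\ell=\delta P+O(\epsilon\delta+\delta X+\sqrt\Omega),\qquad
|w|+|z|\lesssim\delta+X+\sqrt\Omega\quad\text{on }\mathcal I .
\end{equation}
Write $\cR$ for any term that, for large $n$, is bounded by
$C\epsilon(X^2+\delta h)+C_\epsilon\Omega$ with $C$ independent of $\epsilon$. Since
$\delta^2\le\delta h$, Young's inequality shows that $(\delta+X+\sqrt\Omega)\sqrt\Omega$ is such a
term.

The gradient of $F$ vanishes at $\bU$, so $F_\ell=F(w_*,z_*)+\cR$. Proposition
\ref{prop:barrier}(iii) and \eqref{etaP} then give
\[
-F_\ell\ge-\frac{\alpha_0}2\delta^2P^2-\alpha_1\delta Pz_*+c_bX^2+\cR .
\]
Next, $(\zeta\eta)_\ell=\cR$. Since $m-\rho+1=z+O(w^2+z^2)+o(\delta)$ on $\mathcal I$,
\[
\alpha_1\delta P(m-\rho+1)_\ell=\alpha_1\delta Pz_*+\cR .
\]
Finally, we freeze the coefficients of $\mathcal V$ and of $\eta_x$ at the rest state. By
\eqref{grad} and \eqref{etaP},
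\[
\mathcal V_\ell=\frac\kappa2(u_x+c_x)_\ell+\cR=\frac\kappa2\partial_y\eta_\ell+\cR
\ge\frac{\kappa\delta}2\big(\varphi_{yy}+\partial_y(\hat\xi_n)_\ell\big)-CK^{-2}\sqrt\Omega+\cR .
\]
The last step uses \eqref{second} and \eqref{Jb}. We insert these estimates in \eqref{Gam}. The terms
containing $z_*$ cancel. Since $\delta^2=a_n\delta h$ and $\kappa\delta=\nu_n\delta h$, we obtain
\[
\delta h\,g_n'\ge2\iota\,\delta h+c_bX^2-C\epsilon(X^2+\delta h)-C_\epsilon\Omega-CK^{-2}\sqrt\Omega .
\]
Choosing $\epsilon$ with $C\epsilon\le\min\{\iota,c_b\}$ proves \eqref{claim}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fin}}
It remains to prove the subsolution property and the strong convergence. We use three steps.

\smallskip
1. \emph{Weak limits.} By (P3), there are $r_n\to0$ with $\delta/r_n\to0$ such that \eqref{conc}
holds with $r=r_n$. Put
\[
Z_n=\delta^{-1}\eta_-,\qquad V_n^\flat=\delta^{-1}w\one_{d\le r_n},\qquad
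Z_n^\flat=\delta^{-1}z\one_{d\le r_n}.
\]
The last two are bounded in $L^\infty_\tau L^2_y$. By \eqref{ptw}, they differ from $V_n$ and $Z_n$
by $O(\delta/r_n)$ in $L^\infty_\tau L^1_y$. Thus $V_n^\flat\rightharpoonup V$ in $L^2$. Reflection
symmetry gives
\[
\pin Z_n(\tau,y)=\pin V_n(\tau,-y-2\tau/h).
\]
Since $\pin V_n$ converges uniformly, $Z_n\rightharpoonup0$ as measures, and $(\pin Z_n)^2$ converges
weakly to a function of $\tau$ alone. Let $\overline{V^2}$ and $\overline{Z^2}$ be weak limits of
$(V_n^\flat)^2$ and $(Z_n^\flat)^2$ as measures.

Suppose that a function $f$ of the state satisfies $|f|\lesssim1+\rho^{\gamma+1}+\rho\hu^2$, and that
$f=Q(w,z)+O(d^3)$ near $\bU$ for a quadratic form $Q$. By the choice of $r_n$,
\begin{equation}\label{quad}
\delta^{-2}f(\hU)-Q(V_n^\flat,Z_n^\flat)\longrightarrow0\qquad\text{in }L^1((0,T)\times\T).
\end{equation}

If $\nu>0$, then $\delta^{-1}w$ and $\delta^{-1}z$ are bounded in $L^2_\tau H^1_y$ by \eqref{ux}. At
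each time, the set $\{d>r_n\}$ has measure $O(\delta^2/r_n^2)$. So these functions differ from
$V_n^\flat$ and $Z_n^\flat$ by $o(1)$ in $L^2$. Interpolation with the convergence in
$L^2_\tau H^{-1}_y$ gives
\begin{equation}\label{strongnu}
V_n^\flat\to V\quad\text{strongly in }L^2\qquad\text{if }\nu>0 .
\end{equation}
In this case we also get $\nu_n\delta^{-1}u_x\rightharpoonup\frac\nu2V_y$. The same limit holds for
$\nu=0$, directly by \eqref{ux}.

\smallskip
2. \emph{The two waves decouple.} We claim that $V_n^\flat Z_n^\flat\rightharpoonup0$. The momentum
equation reads
\[
(\rho\hu)_t+\big(\rho\hu u+p(\rho)-p(1)-\kappa u_x\big)_x=\rho(\zeta-u\zeta_x).
\]
Test it with $h\delta^{-2}\varphi(ht,x-t)\pin\rho$, where $\varphi\in C_c^\infty((0,T)\times\T)$. Use
$\partial_t\pin\rho=-m$, $|\pin\rho|\lesssim\delta$, and $\kappa\|u_x\|\|\rho-1\|\lesssim D$. By (P1)
and (P2),
\[
\delta^{-2}\iint\varphi\big((\rho-1)(p(\rho)-p(1))-\rho\hu^2\big)
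+\varphi_y\,\pin\rho\,\big(p(\rho)-p(1)-\rho\hu\big)\d y\d\tau\longrightarrow0 .
\]
The first bracket is $-wz+O(d^3)$ near $\bU$. The second is $-\delta Z_n+O(e)$. Also
$2\pin\rho=\delta(\pin V_n-\pin Z_n)$. By \eqref{quad},
\[
\iint\varphi\,V_n^\flat Z_n^\flat
=-\frac12\iint\varphi_y\,Z_n\,\pin V_n-\frac14\iint\varphi_{yy}(\pin Z_n)^2+o(1).
\]
Both integrals on the right tend to zero by Step 1.

\smallskip
3. \emph{Conclusion.} We pass to the limit in \eqref{pot}, using \eqref{etam}, \eqref{quad}, and
Proposition \ref{prop:barrier}(i):
\[
G^b_\tau+\frac\alpha2\overline{V^2}-ab\,\overline{Z^2}=\frac\nu2V_y .
\]
All $G^b$ have the same initial value, so $G^b$ is an affine function of $b$. Hence $G^b$ converges
uniformly, as $b\to0$, to $G=2G^{1/2}-G^1$. By Proposition \ref{prop:super} and (B1), $G$ is a
supersolution of \eqref{HJ}. Moreover $G_y=V-\xi$, and
\begin{equation}\label{limeq}
G_\tau+\frac\alpha2\overline{V^2}=\frac\nu2V_y .
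\end{equation}
We have $\overline{V^2}\ge V^2$. By Jensen's inequality, a space-time mollification of $G$ is thus a
classical subsolution of \eqref{HJ} with mollified $\xi$. So $G$ is also a subsolution, and it is the
viscosity solution with datum $\pin V_0$.

If $\alpha>0$, then (B2) and \eqref{limeq} give $\overline{V^2}=V^2$, so $V_n^\flat\to V$ strongly in
$L^2$. If $\alpha=0$, then $\nu=1$ and \eqref{strongnu} applies. Finally, (P2), \eqref{quad}, and
reflection symmetry give
\[
\cA_n-V_n^\flat\to0\ \text{ in }L^2((0,T)\times\T),\qquad
\delta^{-2}E-\tfrac12\|V_n^\flat\|^2\to0\ \text{ in }L^1(0,T).
\]
This proves Proposition \ref{prop:fin} and Theorem \ref{thm1}. \qed

\section{Convergence of Invariant Measures}\label{sec:I}

It is enough to prove Theorem \ref{thm2} for the averages \eqref{avg}. Indeed, let $\mu$ be
invariant, and start a solution from $\mu$ conditioned on $\{\cE\le R\}$. All time averages of this
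solution are within $\mu(\cE>R)$ of $\mu$ in total variation, and $R$ is arbitrary.

So let $\mu$ be given by \eqref{avg}, with $h\le1$. Then $\int f\d\mu=\ex_Sf$. By \eqref{diss} and
the lower bound on $S$,
\begin{equation}\label{budget}
\ex\int_0^{4S}D\d t\lesssim IS,\qquad \er_S(A)\lesssim I\quad\text{for every set }A .
\end{equation}
We estimate the distribution of $E$ in three ranges.

\subsection{High energies}

\begin{proposition}\label{prop:high}
There is $L_1$, depending only on $\gamma$ and $\sigma$, such that $\mu(E\ge L_1^2)\lesssim I$.
\end{proposition}

\begin{proof}
Fix $\phi\in C_c^\infty((\frac12,8))$ with $0\le\phi\le1$ and $\phi=1$ on $[1,4]$. For large $L$, put
\[
\ex^Lf=\ex_S\big(\phi(E/L^2)f\big),\qquad P=\ex^L1,\qquad
\er=\er_S\big(\tfrac12L^2\le E\le8L^2\big).
\]
We prove that $P\lesssim\er$ for $L\ge L_1$. Summation over dyadic $L$ and \eqref{budget} then give
the result.

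\smallskip
1. \emph{A fixed fraction of the mass is fast.} Let $\Pi=\av{\rho^{\gamma+1}}$. We have
$\cT(1,v)=\Pi/\gamma-\av{\rho u^2+p}$. So Lemma \ref{lem:int} gives
\begin{equation}\label{Pi}
\ex^L(\Psi\Pi)\lesssim L^2\,\ex^L\Psi+L\er
\end{equation}
whenever $\Psi\ge0$ and $\phi(E/L^2)\Psi$ is a slow weight. Take $\Psi=1$ and use
$\rho^\gamma\le L^{-1/\gamma}\rho^{\gamma+1}+L^{1-1/\gamma}\rho$. This yields
\begin{equation}\label{cold}
\ex^L\av{\rho c^2}\lesssim L^{2-1/\gamma}(P+\er).
\end{equation}
Let $l=L/24$. On the support of the weight,
$L^2\le2E\le Y_{12l}+\frac14L^2+C\av{\rho c^2}$. Lemmas \ref{lem:int} and \ref{lem:tail} now give,
for large $L$,
\begin{equation}\label{fast}
P\lesssim\ex^LN_l+\er .
\end{equation}

2. \emph{The fast velocities are spread out.} Let $\chi=\vartheta_{l/4}$ and
$\psi_k=\chi(v)\mathrm e^{ikv}$, and set
\[
f(k)=\av{\eta^{\psi_k}},\qquad \cS=\int_0^\infty\mathrm e^{-k}|f(k)|^2\d k,\qquad
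N=\av{\rho c^{1/2}}\le\av{\rho c^2}^{1/4}.
\]
We have $|\psi_k|\le1$ and $|\psi_k|_*\lesssim(1+k)^2$. So $\cS$, $\Re f(k)$, and $\Im f(k)$ may be
used as factors in slow weights. All constants grow at most polynomially in $k$, and are integrable
against $\mathrm e^{-k}$. We claim that
\begin{equation}\label{spread}
\ex^L(L\cS)\lesssim P+\er .
\end{equation}

Consider the state-dependent function
\[
g(v)=\Re\int_0^\infty\mathrm e^{-k}\,\overline{f(k)}\,\psi_k(v)\d k .
\]
It is supported in $\{v\ge l/4\}$. It is nonnegative, because
$\int_0^\infty\mathrm e^{-k}\cos(kv)\d k>0$. Also $\av{\eta^g}=\cS$, and
$\|g\|_{L^2(\R)}\lesssim\sqrt\cS$ by Plancherel's theorem. Since $\lambda>-\frac12$, the density of
$s$ is square integrable. Therefore $\M g(v)\lesssim c^{-1/2}\sqrt\cS$, and
\[
\av{q^g}=\av{\eta^{vg}}-(1-\theta)\av{\rho c\,\M(sg(v))}\ge\frac l4\cS-CN\sqrt\cS .
\]
Fix a smooth nonincreasing $\psi_-$ with $\psi_-(v)+\psi_-(-v)=1$ and $\psi_-=0$ on $[1,\infty)$. By
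symmetry, $\av{\eta^{\psi_-}}=\frac12$. By \eqref{odd} applied to $1-2\psi_-$, we have
$\av{q^{\psi_-}}\le0$. Hence
\[
\tfrac12\av{q^g}\le\av{B(\psi_-,g)}-\cT(\psi_-,g).
\]
By \eqref{comm}, $B(\psi_-,g)$ vanishes unless $c\gtrsim L$. So
$|B(\psi_-,g)|\lesssim\rho^2c^{1/2}\sqrt\cS\,\one_{c\gtrsim L}\lesssim L^{-3/2}\rho^{\gamma+1}\sqrt\cS$.
Since $N\lesssim\sqrt L$, we obtain, for every $\epsilon\in(0,1)$,
\[
\frac l8\cS\le-\cT(\psi_-,g)+C\big(1+L^{-2}\Pi\big)\big(\epsilon L\cS+\epsilon^{-1}\big).
\]
The term $\cT(\psi_-,g)$ is the integral of
$\Re f(k)\,\cT(\psi_-,\Re\psi_k)+\Im f(k)\,\cT(\psi_-,\Im\psi_k)$ against $\mathrm e^{-k}\d k$. By
Lemma \ref{lem:int}, its $\ex^L$ average is $O(\er)$. Using \eqref{Pi} with $\Psi=\cS$ and $\Psi=1$,
and taking $\epsilon$ small, we get \eqref{spread}.

\smallskip
3. \emph{Spread-out gas must dissipate.} Now let $0<\epsilon\le\frac1{24}$ be a new parameter, and
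let $L$ be so large that $R:=\epsilon L\ge2$. We have $\av{q^{\psi_k}}=-if'(k)-(1-\theta)j(k)$, where
$j(k)=\av{\rho c\,\M(s\psi_k(v))}$. By Plancherel's theorem and Minkowski's inequality,
$\|j\|_{L^2(\R)}\lesssim N$. By \eqref{comm},
\begin{align*}
\cT_k:=\cT(\Re\psi_k,\Im\psi_k)
&=\frac\theta2\big\langle\rho^2\M\big(\chi(v)\chi(v')(v'-v)\sin k(v'-v)\big)\big\rangle\\
&\quad+\frac12\partial_k|f|^2+(1-\theta)\Im(\bar fj).
\end{align*}
We integrate this over $k>0$ against $\varpi(k)=\mathrm e^{-k}-\mathrm e^{-Rk}$. Note that
$\varpi(0)=0$, $0\le\varpi\le\mathrm e^{-k}$, $\varpi'\le R\mathrm e^{-k}$, and
\[
\int_0^\infty\varpi(k)\,v\sin(kv)\d k=\frac{v^2(R^2-1)}{(1+v^2)(R^2+v^2)}\ge0 .
\]
For $\rho_0\in(0,1)$, let $\mathcal G=\{\rho\ge\rho_0,\ c\le R/4,\ u\ge3l/4\}$. On $\mathcal G$ we
have $\chi(v)=\chi(v')=1$ and $|v-v'|\le R/2$. So the first term of $\cT_k$ produces a nonnegative
integrand that is $\gtrsim\rho^2\min\{1,c^2\}$ on $\mathcal G$. It follows that
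\[
c(\rho_0)\av{\rho\one_{\mathcal G}}\le\int_0^\infty\varpi\,\cT_k\d k+\frac12\epsilon L\cS+CN\sqrt\cS
\]
with $c(\rho_0)>0$. By Young's inequality,
$N\sqrt\cS\le\epsilon L\cS+\epsilon+\epsilon^{-3}L^{-2}\av{\rho c^2}$. By reflection symmetry,
\[
N_l\le\rho_0+16R^{-2}\av{\rho c^2}+2\av{\rho\one_{\mathcal G}} .
\]
Combining these bounds with Lemma \ref{lem:int} and \eqref{cold}--\eqref{spread}, we find
\[
P\le C\rho_0P+C_{\rho_0}\er+C_{\rho_0}\big(\epsilon+\epsilon^{-3}L^{-1/\gamma}\big)(P+\er).
\]
We choose first $\rho_0$, then $\epsilon$, and then $L_1$. This gives $P\lesssim\er$.
\end{proof}

\subsection{Moderate energies}
We use the reduction theorem of Chen and Perepelitsa \cite[Sections 5--7]{CP}. It extends earlier
results, among them \cite{DiP,LPT,LPS,LW}, to measures with unbounded support for all $\gamma>1$. The
pressure in \cite{CP} differs from ours by a constant factor, which a rescaling removes.

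\begin{theorem}[\cite{CP}]\label{thm:CP}
Let $\pi$ be a probability measure on $\{\rho>0\}\cup\{(0,0)\}\subset\HH$ with
$\pi(\rho^{\gamma+1}+\rho|u|^3)<\infty$, where $\pi(f)=\int f\d\pi$. Suppose that
\begin{equation}\label{tartar}
\pi\big(B(\psi_1,\psi_2)\big)-\pi(\eta^{\psi_1})\pi(q^{\psi_2})+\pi(\eta^{\psi_2})\pi(q^{\psi_1})=0
\end{equation}
for all $\psi_1,\psi_2\in C_c^\infty(\R)$. Then $\pi$ is a Dirac mass in the variables $(\rho,m)$.
\end{theorem}

\begin{proposition}\label{prop:mid}
For $0<s_0<L_1$ there are $h_0,C>0$ such that $\mu(s_0^2\le E\le L_1^2)\le CI$ whenever $h\le h_0$.
\end{proposition}

\begin{proof}
Let $\Phi=\phi(E)$, where $0\le\phi\in C_c^\infty((0,\infty))$ equals $1$ on $[s_0^2,L_1^2]$. If the
claim fails, there are averages $\mu_n$ with $I_n/\int\Phi\d\mu_n\to0$. Let $\ex_n$ be the
expectation under the probability measure proportional to $\Phi\mu_n$. By \eqref{budget}, the errors
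in Lemma \ref{lem:int} tend to zero under this normalization.

Put $y(l)=\limsup_n\ex_nY_l$. The energy is bounded on the support of $\Phi$, so Lemma
\ref{lem:tail} gives $y(12l)\lesssim l^{-2}\min\{1,y(l)\}$. Thus $y(l)$ decays faster than any power
of $l$.

Let $\pi_n$ be the distribution of $x\mapsto(\rho,m)(x)$, which is a random probability measure on
$\HH$. The energy bound gives tightness, so $\pi_n\to\pi$ in law along a subsequence. The decay of
$y$ has two consequences. First, $\ex\,\pi(\rho^{\gamma+1}+|m|^3/\rho^2)<\infty$ by lower
semicontinuity. In particular, $\pi$ charges the line $\rho=0$ only at the origin. Second, we may
pass to the limit in $\pi_n(f)$, in law and in expectation, for every continuous $f$ with
$|f|\lesssim1+\rho^{\gamma+1}+\rho u^2$. Hence $\pi(\rho)=1$ and $\pi(m)=0$.

By \eqref{cpt} and Lemma \ref{lem:int}, the left side of \eqref{tartar} has zero expectation against
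every $C_b^2$ function of finitely many variables $\pi(\eta^\psi)$, $\psi\in C_c^\infty$. Let
$\bar\pi$ be the conditional expectation of $\pi$ given all these variables. Then almost surely
$\bar\pi$ satisfies \eqref{tartar} for a countable dense family of generators, and so for all of
them. By Theorem \ref{thm:CP}, $\bar\pi$ is the Dirac mass at $\bU$. The same is then true of $\pi$.

The function $e_l=H(\rho)+\frac12\rho\min\{u^2,l^2\}$ is continuous on $\HH$ and vanishes at $\bU$.
Since $E\le\pi_n(e_l)+Y_l$, we get $\limsup_n\ex_nE\le y(l)$ for every large $l$. This is impossible,
because $E$ is bounded away from zero on the support of $\Phi$.
\end{proof}

\subsection{Low energies}

\begin{proposition}\label{prop:low}
There is $s_0\in(0,1)$ with the following property. Let $s,\kappa\in(0,s_0]$, put
$h'=\max\{s,\kappa\}$, and assume $I\le s_0s^2h'$. If $s^2\le E(0)\le4s^2$ almost surely, then
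\[
\ex\int_0^{3/h'}D\d t\ge s_0s^2 .
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $s_0=1/n$. Along a subsequence, Proposition \ref{prop:fin}
applies to them with $s$ in place of $\delta$, with $T=3$, and with $\varsigma=0$. By \eqref{energy}
and \eqref{diss},
\[
s^{-2}\sup_{t\le3/h'}|E(t)-E(0)|\longrightarrow0\qquad\text{in probability}.
\]
So the limit $V$ solves the unforced equation \eqref{B}, and $\|V(\tau)\|^2$ equals a constant in
$[2,8]$ for almost every $\tau\in(0,3)$. This contradicts (B3).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{sec:end}
Take $s_0$ from Proposition \ref{prop:low}, and $h_0\le s_0$ from Proposition \ref{prop:mid}. By
Propositions \ref{prop:high} and \ref{prop:mid},
\begin{equation}\label{above}
\mu(E\ge s_0^2)\lesssim I .
\end{equation}
Let $s_0^{-1/2}\delta\le s\le s_0$ and $h'=\max\{s,\kappa\}$. Then $I\le s_0s^2h'$. We apply
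Proposition \ref{prop:low} from time $t$, conditionally on $\{s^2\le E(t)\le4s^2\}$, and get
\[
s_0s^2\,\mathbb P\big(s^2\le E(t)\le4s^2\big)\le\ex\int_t^{t+3/h'}D\d t' .
\]
Average over $t\in[0,S]$ and note that $1/h'\le1/I\le S$. By \eqref{budget},
$\mu(s^2\le E\le4s^2)\lesssim I/(s^2h')$. Dyadic summation and \eqref{above} give \eqref{tail} for
$s\ge s_0^{-1/2}\delta$. For smaller $s$ the bound is trivial. This proves (i).

For (ii), let $U_n$ be a solution with initial law $\mu_n$. Its law is that of the original solution
shifted by a time chosen uniformly in $[0,S_n]$. By (i) and \eqref{budget}, it satisfies \eqref{hyp}
with $T=1$ and $\varsigma=1$. For $t\le1/h_n$, the law of $U_n(t)$ is within $t/S_n\le\delta_n^2$ of
$\mu_n$ in total variation. Take any subsequence along which Proposition \ref{prop:fin} applies, and
let $V$ be the limit.

Let $f$ be bounded and Lipschitz on $L^2(\T)$, and let $\bar f$ be its average over translations. For
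$0\le\tau_1<\tau_2\le1$, consider the functionals
\[
X\longmapsto\frac1{\tau_2-\tau_1}\int_{\tau_1}^{\tau_2}f\big(X(\tau,\cdot-\tau/h_n)\big)\d\tau
\]
on $L^2((0,1)\times\T)$. They are uniformly bounded and uniformly Lipschitz. They converge to the
average of $\bar f(X(\tau))$ over $(\tau_1,\tau_2)$ when $X$ is a step function in time, and hence
for every $X$. Evaluating them at $\cA_n$, we obtain
\begin{equation}\label{final}
\int f\circ\cA\d\mu_n\longrightarrow
\frac1{\tau_2-\tau_1}\int_{\tau_1}^{\tau_2}\ex\,\bar f(V(\tau))\d\tau .
\end{equation}
So $\cA_\#\mu_n$ converges weakly on $L^2(\T)$ to a translation-invariant probability measure
$\omega$, and $\omega$ is the law of $V_0$.

The noise $\xi$ is homogeneous and independent of $V_0$. The law of each $V(\tau)$ is therefore
translation invariant, and $\bar f$ may be replaced by $f$ in \eqref{final}. The limit does not depend
on $\tau_1,\tau_2$, and $\pin V$ is continuous in time. Hence $V(\tau)$ has law $\omega$ for every
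$\tau\in[0,1]$. Thus $\omega$ is invariant for \eqref{B}. By Proposition \ref{prop:uniq} it is the only
invariant measure, so the whole sequence converges. \qed

\begin{thebibliography}{99}

\bibitem{BK} A.~Boritchev and S.~Kuksin, \emph{One-Dimensional Turbulence and the Stochastic Burgers
Equation}, Math. Surveys Monogr. 255, Amer. Math. Soc., 2021.

\bibitem{BFH} D.~Breit, E.~Feireisl, and M.~Hofmanov\'a, Incompressible limit for compressible fluids
with stochastic forcing, \emph{Arch. Ration. Mech. Anal.} 222 (2016).

\bibitem{BFHM} D.~Breit, E.~Feireisl, M.~Hofmanov\'a, and B.~Maslowski, Stationary solutions to the
compressible Navier-Stokes system driven by stochastic forces, \emph{Probab. Theory Related Fields}
174 (2019).

\bibitem{CKV} G.~Chen, M.-J.~Kang, and A.~F.~Vasseur, From Navier-Stokes to BV solutions of the
barotropic Euler equations, arXiv:2401.09305.

\bibitem{CCY} G.-Q.~G.~Chen, M.~Coti Zelati, and C.~C.~Yeung, Vanishing Mach number limit of
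stochastic compressible flows, arXiv:2311.14660.

\bibitem{CP} G.-Q.~Chen and M.~Perepelitsa, Vanishing viscosity limit of the Navier-Stokes equations
to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010);
arXiv:0910.2360.

\bibitem{CXZ} G.-Q.~Chen, W.~Xiang, and Y.~Zhang, Weakly nonlinear geometric optics for hyperbolic
systems of conservation laws, \emph{Comm. Partial Differential Equations} 38 (2013).

\bibitem{CGT} M.~Coti Zelati, N.~Glatt-Holtz, and K.~Trivisa, Invariant measures for the stochastic
one-dimensional compressible Navier-Stokes equations, \emph{Appl. Math. Optim.} 83 (2021).

\bibitem{CIL} M.~G.~Crandall, H.~Ishii, and P.-L.~Lions, User's guide to viscosity solutions of
second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{Dan} R.~Danchin, Zero Mach number limit for compressible flows with periodic boundary
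conditions, \emph{Amer. J. Math.} 124 (2002).

\bibitem{DOW} C.~De Lellis, F.~Otto, and M.~Westdickenberg, Minimal entropy conditions for Burgers
equation, \emph{Quart. Appl. Math.} 62 (2004).

\bibitem{DiP} R.~J.~DiPerna, Convergence of the viscosity method for isentropic gas dynamics,
\emph{Comm. Math. Phys.} 91 (1983).

\bibitem{DM} R.~J.~DiPerna and A.~Majda, The validity of nonlinear geometric optics for weak
solutions of conservation laws, \emph{Comm. Math. Phys.} 98 (1985).

\bibitem{DPS} D.~Donatelli, L.~Pescatore, and S.~Spirito, Invariant measures for the one-dimensional
stochastic Navier-Stokes-Korteweg equations, arXiv:2606.07423.

\bibitem{EKMS} W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai, Invariant measures for Burgers equation with
stochastic forcing, \emph{Ann. of Math.} 151 (2000).

\bibitem{Ev} L.~C.~Evans, The perturbed test function method for viscosity solutions of nonlinear
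PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).

\bibitem{GP} F.~Golse and B.~Perthame, Optimal regularizing effect for scalar conservation laws,
\emph{Rev. Mat. Iberoam.} 29 (2013).

\bibitem{KP} B.~B.~Kadomtsev and V.~I.~Petviashvili, Acoustic turbulence, \emph{Sov. Phys. Dokl.} 18
(1973).

\bibitem{KV} M.-J.~Kang and A.~F.~Vasseur, Criteria on contractions for entropic discontinuities of
systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 222 (2016).

\bibitem{LW} P.~G.~LeFloch and M.~Westdickenberg, Finite energy solutions to the isentropic Euler
equations with geometric effects, \emph{J. Math. Pures Appl.} 88 (2007).

\bibitem{LPS} P.-L.~Lions, B.~Perthame, and P.~E.~Souganidis, Existence and stability of entropy
solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian
coordinates, \emph{Comm. Pure Appl. Math.} 49 (1996).

\bibitem{LPT} P.-L.~Lions, B.~Perthame, and E.~Tadmor, Kinetic formulation of the isentropic gas
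dynamics and $p$-systems, \emph{Comm. Math. Phys.} 163 (1994).

\bibitem{Mas} N.~Masmoudi, Incompressible, inviscid limit of the compressible Navier-Stokes system,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem{Sch} S.~Schochet, Resonant nonlinear geometric optics for weak solutions of conservation
laws, \emph{J. Differential Equations} 113 (1994).

\bibitem{Sin} Ya.~G.~Sinai, Two results concerning asymptotic behavior of solutions of the Burgers
equation with force, \emph{J. Stat. Phys.} 64 (1991).

\end{thebibliography}
\end{document}
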